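\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Hh}{\mathbf{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
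\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Multiplicative independence of conjugate singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the roots of the Hilbert class polynomial of any
  sufficiently large discriminant~$\Delta$ are multiplicatively
  independent, and we determine the height of every product of their
  powers up to a factor~$|\Delta|^{\eps}$. Apart from finitely many
  discriminants, this settles a problem left open by Kowalski and
  Untrau. We also show that every relation between singular moduli of
  large fundamental discriminants has exponents that are constant on
  genera.
\end{abstract}

\maketitle

\section{Introduction}

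This paper starts from the work of Kowalski and Untrau~\cite{ku} on
``ultra-short'' sums, which run over the roots of a fixed integral
polynomial modulo a large prime. They showed that the distribution of
such sums of additive or multiplicative characters is governed by the
additive or multiplicative relations between the complex roots. One of
their examples is the Hilbert class polynomial~$H_{\Delta}$, whose
roots are the \emph{singular moduli} of discriminant~$\Delta$. These
are the $j$-invariants of the elliptic curves with complex
multiplication by the order of that discriminant. They proved that
there is no additive relation when $\Delta\not=-3$, and left the
multiplicative case open~\cite[\S\,6]{ku}.

Multiplicative relations between singular moduli have been much studied
in connection with the André--Oort and Zilber--Pink conjectures, when
the number~$n$ of factors is \emph{fixed}. Pila and Tsimerman~\cite{pt}
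proved that there are only finitely many minimal dependent $n$-tuples
for each~$n$ (see~\cite{fowler2,aef} for extensions). Explicit results
are due to Bilu, Luca and Pizarro-Madariaga~\cite{blp} and
Riffaut~\cite{riffaut} for $n=2$, and to Fowler~\cite{fowler} and Bilu,
Gun and Tron~\cite{bgt} for $n=3$. A full Galois orbit has
$|\Delta|^{1/2+o(1)}$ elements. Relations in which all its elements
have the same exponent are excluded because singular moduli are not
units (Habegger~\cite{hab} for large~$|\Delta|$, then Bilu, Habegger
and Kühne~\cite{bhk} and Li~\cite{li}).

We treat the full orbit with arbitrary exponents. We state the simplest
case here, and more general versions are found in
Sections~\ref{sec-main},~\ref{sec-sums} and~\ref{sec-several}. We write
$\hgt$ for the absolute logarithmic Weil height.

\begin{theorem}[Independence of conjugate singular moduli]\label{th-1}
  Let $\eps>0$. Let $\Delta$ be a negative discriminant, not
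  necessarily fundamental, and let $Z_{\Delta}$ be the set of the $h$
  roots of~$H_{\Delta}$. Assume that $|\Delta|$ is large enough in
  terms of~$\eps$.
  \par
  \emph{(1)} The elements of $Z_{\Delta}$ are multiplicatively
  independent. More precisely, every function
  $\alpha\colon Z_{\Delta}\to\Zz$ satisfies
  $$
  |\Delta|^{-\eps}\sum_{x\in Z_{\Delta}}|\alpha(x)|\leq
  \hgt\Bigl(\prod_{x\in Z_{\Delta}}x^{\alpha(x)}\Bigr)\leq
  |\Delta|^{\eps}\sum_{x\in Z_{\Delta}}|\alpha(x)|.
  $$
  \par
  \emph{(2)} Let $q\to+\infty$ through primes totally split in the ring
  class field of discriminant~$\Delta$, and let $\xi$ be a uniformly
  random character of~$\Ff_q^{\times}$. Then
  $$
  \sum_{\substack{x\in\Ff_q\\H_{\Delta}(x)=0}}\xi(x)
  $$
  converges in law to a sum of $h$ independent random variables, each
  uniform on the unit circle.
\end{theorem}

\begin{example}
  (1) For large $|\Delta|$, a product of powers of distinct elements of
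  $Z_{\Delta}$ is rational only if every element of $Z_{\Delta}$ occurs
  with the same exponent. More generally, the field generated by the
  product can be read off from the exponents
  (Corollary~\ref{cor-field}).
  \par
  (2) The theorem remains true if $x$ is replaced by $v(x)$, for a fixed
  non-constant $v\in\Zz[X]$. This is the generality of~\cite[\S\,6]{ku}.
  Its first part also holds for the differences $x-a$, where $a$ is any
  fixed algebraic number.
  \par
  (3) Independence fails if several discriminants are allowed, however
  large they are. For large fundamental discriminants, we will see that
  the exponents of any relation are constant on each genus, and that
  ``genus'' cannot be replaced by ``Galois orbit''.
\end{example}

The additive argument of~\cite{ku} uses the fact that one root is much
larger than all the others. This is lost on taking logarithms. We
instead split $\log|j|$ into the function of Kronecker's limit formula
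and a square-integrable remainder. On the class group, the non-trivial
Fourier coefficients of the first part are essentially
$|\Delta|^{1/2}L(1,\chi)$, while subconvexity makes those of the
remainder smaller by a power of~$|\Delta|$. This gives independence.
For the height we must invert $\log|j|$ in the $\ell^1$ norm, which we
do by means of an Euler product in the group algebra.

\begin{remark}
  (1) The use of $L(1,\chi)\not=0$ comes from the classical proof of the
  independence of elliptic units (see~\cite{siegel,ram}). The
  combination of equidistribution with linear forms in elliptic
  logarithms, to control the singularity of $\log|j-a|$, is taken from
  Habegger~\cite{hab}, who needed it for the trivial character.
  \par
  (2) We use Siegel's theorem, so the threshold for $|\Delta|$ is
  ineffective, and we do not determine the exceptional discriminants.
  We do not address the question in~\cite[\S\,2]{ku} about a fixed
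  additive frequency and a varying prime.
\end{remark}

\subsection*{Notation}

We view $\Qb$ as a subfield of~$\Cc$. We put $N=|\Delta|$ and write
$\Delta=Df^2$, where $D$ is the discriminant of
$K=\Qq(\sqrt{\Delta})$. For $e\geq 1$, let $\Oc_e$ be the order of
conductor~$e$ in~$K$, let $G_e$ be its class group, and let
$w_e=|\Oc_e^{\times}|/2$. The norm of an ideal $\fb$ is
denoted~$|\fb|$. We put $G=G_f$, so that $h=|G|$, and we note that
$w_f=1$ if $N>4$. The class number formula and Siegel's theorem give
\begin{equation}\label{eq-h}
  N^{1/2-\eps}\ll_{\eps} h\ll N^{1/2}\log N.
\end{equation}
A character $\chi$ of~$G$ has a conductor $c\mid f$. For $e\mid f$, it
factors through $G_e$ if and only if $c\mid e$. We write $L(s,\chi)$
for the $L$-function of the associated primitive Hecke character.

Let $Y=\SL_2(\Zz)\backslash\Hh$, with its standard fundamental
domain~$F$, its hyperbolic probability measure~$\mu$ and its
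non-negative Laplacian~$\mcL$. An ideal class is a homothety class of
lattices, hence a point of~$Y$, so functions on~$Y$ restrict to
functions on~$G$. The map $j$ is a bijection from $G$ to~$Z_{\Delta}$.
Let $K_{\Delta}=K(Z_{\Delta})$. We identify $\Gal(K_{\Delta}/K)$
with~$G$ in such a way that $\fb$ sends $j(\fa)$ to $j(\fa\fb)$.
Complex conjugation sends $j(\fa)$ to $j(\fa^{-1})$. The \emph{genera}
are the cosets of~$G^2$ in~$G$, or their images in~$Z_{\Delta}$.
See~\cite{cox} for these facts.

The space $C(G)$ of complex functions on~$G$ is an algebra for
convolution, with unit~$\mathbf{e}$. Our normalizations are
$$
(\alpha*\beta)(\fb)=\sum_{\fa\in G}\alpha(\fa)\beta(\fa^{-1}\fb),
\quad\quad
\widehat{\alpha}(\chi)=\sum_{\fa\in G}\chi(\fa)\alpha(\fa),
$$
and $\alpha^{-1}$ always denotes the convolution inverse. For
$r\in\{1,2\}$, we write $\|\cdot\|_r$ both for the $\ell^r$ norm with
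respect to counting measure and for the corresponding operator norm.
Convolution by~$\beta$ has norm $\|\beta\|_1$ on~$\ell^1$, and norm
$\max_{\chi}|\widehat{\beta}(\chi)|\leq\|\beta\|_1$ on~$\ell^2$. Fourier
inversion and the Cauchy--Schwarz inequality show that every
function~$\beta$ and every linear operator~$T$ on $C(G)$ satisfy
\begin{equation}\label{eq-norms}
  \|\beta\|_1\leq\sum_{\chi}|\widehat{\beta}(\chi)|,\quad\quad
  \|T\|_1\leq h^{1/2}\|T\|_2.
\end{equation}

Implied constants, and the meaning of ``$N$ large'', may depend on the
parameters $\eps$ and~$\kappa$ and on the fixed rational function under
consideration.

\section{The case of the eta function}\label{sec-eta}

We first study a model for $\log|j|$ whose Fourier coefficients on~$G$
can be computed. Let $\eta$ be the Dedekind eta function, and define a
function on~$Y$ by
$$
\Lambda(z)=-\log\bigl(y^6|\eta(z)|^{24}\bigr),\quad\quad y=\mathrm{Im}(z).
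$$
The product formula for~$\eta$ gives
\begin{equation}\label{eq-lambda}
  |\Lambda(z)-(2\pi y-6\log y)|\leq 1\quad\text{ for } z\in F.
\end{equation}
In particular $\Lambda>0$ and $\mu(\Lambda)=+\infty$.

Let $E(z,s)=y^s+\cdots$ be the Eisenstein series of $\SL_2(\Zz)$.
Kronecker's limit formula (see~\cite[Ch.\,I]{siegel}) states that
\begin{equation}\label{eq-kronecker}
  E(z,s)=\frac{3}{\pi(s-1)}+C+\frac{\Lambda(z)}{2\pi}+O_z(|s-1|)
\end{equation}
as $s\to 1$, where $C$ is a constant. An invertible ideal $\fa$
of~$\Oc_f$ has covolume $|\fa|\sqrt{N}/2$. Writing $E$ as a sum over
lattice points, we therefore get
$$
\zeta(2s)E(\fa,s)=w_f\Bigl(\frac{\sqrt{N}}{2}\Bigr)^s
\sum_{\fb}|\fb|^{-s}\quad\text{ for } \mathrm{Re}(s)>1,
$$
where $\fb$ runs over the invertible integral ideals in the class
$\fa^{-1}$. By conjugation, we may equally sum over the class~$\fa$.

For a prime~$p$, let $A_{p,s}(\fa)$ be the sum of $|\fb|^{-s}$ over the
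invertible integral ideals $\fb$ in the class~$\fa$ whose norm is a
power of~$p$. Invertible ideals factor uniquely into ideals of this
kind, so that
\begin{equation}\label{eq-hecke}
  \sum_{\fa\in G}\chi(\fa)E(\fa,s)=
  \frac{w_f}{\zeta(2s)}\Bigl(\frac{\sqrt{N}}{2}\Bigr)^s
  \prod_p\widehat{A}_{p,s}(\chi).
\end{equation}
If $p\nmid f$, then $\widehat{A}_{p,s}(\chi)$ is the Euler factor of
$L(s,\chi)$ at~$p$. We put $A_p=A_{p,1}$.

\begin{lemma}\label{lm-local}
  \emph{(1)} For every prime~$p$, the function $A_p$ is invertible in
  $C(G)$, and
  $$
  \|A_p\|_1\leq (1-1/p)^{-2},\quad\quad \|A_p^{-1}\|_1\leq (1+1/p)^2.
  $$
  \par
  \emph{(2)} If $\chi$ has conductor~$f$, then the product
  in~\eqref{eq-hecke} is equal to $L(s,\chi)$.
\end{lemma}

\begin{proof}
  (1) If $p\nmid f$, then $A_p$ is the convolution of the geometric
  series $(\mathbf{e}-|\fp|^{-1}[\fp])^{-1}$ over the prime ideals
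  $\fp\mid p$, where $[\fp]$ is the indicator function of the class
  of~$\fp$. Both bounds follow.

  Suppose that $p\mid f$. The ring $B=\Oc_f\otimes\Zz_p$ is local, with
  residue field~$\Ff_p$. The invertible ideals $\fb$ of $p$-power norm
  correspond to the cosets $xB^{\times}$, where $x\in B$ is not a zero
  divisor. These cosets partition $B$ up to a set of additive Haar
  measure zero, and $\vol(xB^{\times})=|\fb|^{-1}\vol(B^{\times})$.
  Hence
  $$
  \|A_p\|_1=\frac{\vol(B)}{\vol(B^{\times})}=\frac{p}{p-1}.
  $$
  The principal ideals $p^k\Oc_f$, for $k\geq 0$, contribute
  $m\mathbf{e}$ to $A_p$, where $m=p^2/(p^2-1)$. The other ideals have
  total mass $p/(p-1)-m=m/p$. A geometric series now gives an inverse
  of norm at most $(m-m/p)^{-1}=1+1/p$.

  (2) Let $p\mid f$. The Euler factor of $L(s,\chi)$ at~$p$ is~$1$. The
  maximal ideal of~$B$ is $pB'$, where $B'=\Oc_{f/p}\otimes\Zz_p$. It is
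  stable under multiplication by the units of~$B'$, and this action
  preserves norms. These units map onto the kernel of $G\to G_{f/p}$,
  on which $\chi$ is non-trivial. So the non-units $x$ contribute zero,
  and $\widehat{A}_{p,s}(\chi)=1$.
\end{proof}

\begin{lemma}\label{lm-tail}
  Let $\kappa>0$ and $P=\exp(N^{\kappa})$. For $N$ large, uniformly for
  $\chi\not=1$ and $1<s\leq 2$, we have
  $$
  \prod_{p>P}\widehat{A}_{p,s}(\chi)=1+O(N^{-1}).
  $$
\end{lemma}

\begin{proof}
  We may assume that $P>f$, so the factors are those of $L(s,\chi)$. The
  prime ideal theorem for Hecke characters~\cite[Th.\,5.13 and
  5.35]{ik} gives
  $$
  \sum_{|\fp|\leq x}\chi(\fp)\log|\fp|=-\frac{x^{\beta}}{\beta}
  +O\bigl(N^{O(1)}x\exp(-c_1\sqrt{\log x})\bigr),
  $$
  with $c_1>0$ absolute. The first term is present only if $\chi$ is
  real and $L(s,\chi)$ has an exceptional zero~$\beta$. In that case
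  $\chi$ is a genus character, and $L(s,\chi)$ is a product of two
  quadratic Dirichlet $L$-functions of conductor at most~$N$. Siegel's
  theorem then gives $1-\beta\gg N^{-\kappa/2}$.

  For $x\geq P$ we have $N\leq(\log x)^{1/\kappa}$, so the sum is
  $O(x\exp(-c_2\sqrt{\log x}))$ for some $c_2>0$ depending on~$\kappa$.
  Partial summation shows that
  $\sum_{|\fp|>P}\chi(\fp)|\fp|^{-s}\ll N^{-1}$. The logarithm of the
  product differs from this sum by $O(P^{-1/2})$.
\end{proof}

\begin{proposition}[Inversion of the main term]\label{pr-inverse}
  Let $\eps>0$. For $N$ large, the restriction of $\Lambda$ to~$G$ is
  invertible in $C(G)$, and $\|\Lambda^{-1}\|_1\leq N^{-1/2+\eps}$.
\end{proposition}

\begin{proof}
  Take $\kappa=\eps/3$ and $P=\exp(N^{\kappa})$. Let $A$ be the
  convolution of the functions $A_p$ for $p\leq P$, and put
  $$
  \beta=\frac{\pi}{6\sqrt{N}}\,A^{-1}.
  $$
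  By Lemma~\ref{lm-local} and the Mertens formula, we have
  $\|\beta\|_1\ll N^{-1/2}(\log P)^2=N^{-1/2+2\kappa}$.

  Let $\chi\not=1$, and let $s\to 1^+$ in~\eqref{eq-hecke}. The first
  two terms of~\eqref{eq-kronecker} disappear in the sum over~$G$, and
  Lemma~\ref{lm-tail} gives
  $$
  \widehat{\Lambda}(\chi)=\frac{6\sqrt{N}}{\pi}\,\widehat{A}(\chi)
  \bigl(1+O(N^{-1})\bigr).
  $$
  This is non-zero, and
  $1/\widehat{\Lambda}(\chi)=\widehat{\beta}(\chi)+O(N^{-1}\|\beta\|_1)$.
  For the trivial character, we use the positivity of~$\Lambda$ and keep
  only the principal class, where $y=\sqrt{N}/2$.
  By~\eqref{eq-lambda}, this gives $\widehat{\Lambda}(1)\geq\sqrt{N}$.

  Thus $\Lambda$ is invertible. By~\eqref{eq-h} and~\eqref{eq-norms}, we
  obtain
  $$
  \|\Lambda^{-1}-\beta\|_1\ll N^{-1/2}+\|\beta\|_1+hN^{-1}\|\beta\|_1
  \ll N^{-1/2+2\kappa},
  $$
  and the result follows.
\end{proof}

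\section{Twisted equidistribution}\label{sec-equi}

The next statement is a twisted form of Duke's theorem~\cite{duke}. For
fundamental discriminants, it goes back to Harcos and Michel~\cite{hm}.
We need it for all orders, so we explain how it follows from published
bounds. The passage to larger conductors by Hecke operators follows an
idea of Clozel and Ullmo~\cite{cu}.

\begin{proposition}\label{pr-smooth}
  There exist absolute constants $\delta_0>0$ and $k\geq 1$, with $k$ an
  integer, such that
  $$
  \sum_{\fa\in G}\chi(\fa)\bigl(\varphi(\fa)-\mu(\varphi)\bigr)\ll
  N^{1/2-\delta_0}\,\|(1+\mcL)^k\varphi\|_{L^2(\mu)}
  $$
  for all~$\Delta$, all characters $\chi$ of~$G$ and all smooth
  compactly supported functions $\varphi$ on~$Y$.
\end{proposition}

\begin{proof}
  Let $u$ be either an $L^2$-normalized Hecke--Maass cusp form of
  eigenvalue $1/4+t^2$, or the function $E(\cdot,1/2+it)$. Let $c$ be
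  the conductor of~$\chi$. For each multiple $e$ of~$c$, we view $\chi$
  as a character of $G_e$ and put
  $$
  W_e=\frac{1}{w_e}\sum_{\fa\in G_e}\chi(\fa)u(\fa).
  $$
  By the spectral expansion of~$\varphi$, the Cauchy--Schwarz inequality
  and Weyl's law, it suffices to prove that
  \begin{equation}\label{eq-weyl}
    W_f\ll (1+|t|)^{O(1)}N^{1/2-\delta_0}.
  \end{equation}

  We first bound $W_c$. Let $\theta_{\chi}$ be the automorphic
  representation of $\mathrm{GL}_2$ over~$\Qq$ induced by~$\chi$. Its
  conductor is $N_c=|D|c^2$. If $u$ is an Eisenstein series, then
  \eqref{eq-hecke} and Lemma~\ref{lm-local}\,(2), applied to~$\Oc_c$,
  give by analytic continuation
  $$
  |W_c|\leq N_c^{1/4}\,\frac{|L(1/2+it,\theta_{\chi})|}{|\zeta(1+2it)|}.
  $$
  If $u$ is cuspidal, then Waldspurger's formula, in the explicit form
  of~\cite[Th.\,4.1]{mw} or \cite[Th.\,1.8]{cst}, gives
  $$
  |W_c|^2\ll N_c^{1/2}\,\frac{L(1/2,u\times\theta_{\chi})}{L(1,\Ad u)}.
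  $$
  The denominators are $\gg(1+|t|)^{-1}$ (see~\cite{hl} for the second).
  The subconvexity theorems of Michel and Venkatesh~\cite[Th.\,1.1 and
  1.2]{mv}, in which the dependence on~$u$ is polynomial, provide an
  absolute $\delta_0>0$ such that
  $$
  L(1/2+it,\theta_{\chi})\ll (1+|t|)^{O(1)}N_c^{1/4-\delta_0},\quad\quad
  L(1/2,u\times\theta_{\chi})\ll (1+|t|)^{O(1)}N_c^{1/2-2\delta_0}.
  $$
  We may assume that $\delta_0\leq 1/10$. In both cases we obtain
  $W_c\ll(1+|t|)^{O(1)}N_c^{1/2-\delta_0}$.

  We next compare $W_f$ with~$W_c$. The sum of $u$ over the sublattices
  of prime index~$p$ of a lattice $\fa$ is $t_pu(\fa)$. Here the roots
  of $X^2-t_pX+p$ have modulus at most $p^{3/4}$ (by~\cite{gj} in the
  cuspidal case). Let $\fa$ be an invertible $\Oc_e$-ideal. Those
  sublattices of index~$p$ whose ring of multipliers is $\Oc_{ep}$
  represent each class of $G_{ep}$ above~$\fa$ exactly $w_e/w_{ep}$
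  times. The others are the lattices $\fp\fa$ with $|\fp|=p$ if
  $p\nmid e$, and the single lattice $p\fa\Oc_{e/p}$ if $p\mid e$.
  Summing against~$\chi$, we get
  $$
  t_pW_e-W_{ep}=
  \begin{cases}
    b_pW_e&\text{ if } p\nmid e,\\
    0&\text{ if } p\mid e\text{ and } c\nmid e/p,\\
    (p-d_p)W_{e/p}&\text{ if } p\mid e,\ p^2\nmid e\text{ and } c\mid e/p,\\
    pW_{e/p}&\text{ if } p^2\mid e\text{ and } c\mid e/p,
  \end{cases}
  $$
  where $b_p=\sum_{|\fp|=p}\bar{\chi}(\fp)$ has modulus at most~$2$, and
  $d_p$ is the Kronecker symbol $(D/p)$. If $e$ has the same $p$-adic
  valuation as~$c$, it follows that
  $$
  (1-t_pX+pX^2)\sum_{n\geq 0}W_{ep^n}X^n=
  \begin{cases}
    (1-b_pX+d_pX^2)W_e&\text{ if } p\nmid c,\\
    W_e&\text{ if } p\mid c.
  \end{cases}
  $$
  Hence $|W_{ep^n}|\leq 4(n+1)p^{3n/4}|W_e|$. Applying this to each
  prime dividing $f/c$ in turn, we find
  $$
  W_f\ll (f/c)^{4/5}|W_c|=(N/N_c)^{2/5}|W_c|.
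  $$
  This implies~\eqref{eq-weyl}, since $2/5\leq 1/2-\delta_0$.
\end{proof}

We will apply this to functions with logarithmic singularities. For a
non-zero $v\in\Qb(X)$, let $\deg v$ be the degree of its numerator minus
that of its denominator, and put
$$
R_v=\log|v\circ j|-(\deg v)\Lambda.
$$
By~\eqref{eq-lambda}, this function is $O(\log y)$ at the cusp. It has
finitely many other singularities, all logarithmic, so it belongs to
$L^2(\mu)$. We put $R_v^0=R_v-\mu(R_v)$. For $N$ large, the set
$Z_{\Delta}$ contains no zero or pole of~$v$, so $R_v^0$ restricts to a
function on~$G$.

\begin{proposition}[The remainder]\label{pr-remainder}
  There is an absolute constant $\delta>0$ such that, for any fixed
  non-zero $v\in\Qb(X)$ and $N$ large, we have
  $$
  \|R_v^0\|_1\ll N^{1/2}(\log N)^2,\quad\quad
  \max_{\chi}\,\bigl|\widehat{R_v^0}(\chi)\bigr|\ll N^{1/2-\delta}.
  $$
\end{proposition}

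\begin{proof}
  We have $R^0_{v_1v_2}=R^0_{v_1}+R^0_{v_2}$, and $R^0_v=0$ if $v$ is
  constant. So we may assume that $v=X-a$ with $a\in\Qb$. We write
  $R=R_v$, and we claim that
  \begin{equation}\label{eq-pointwise}
    R(\fa)\ll\log N\quad\text{ for all } \fa\in G.
  \end{equation}

  Let $\tau\in F$ represent~$\fa$. It is a quadratic number with
  $\hgt(\tau)\ll\log N$ and $\mathrm{Im}(\tau)\leq\sqrt{N}/2$. The claim
  is therefore clear unless $\tau$ is close to one of the finitely many
  points $\tau_0\in\bar{F}$ with $j(\tau_0)=a$. Near such a point we
  have $|j(\tau)-a|\gg|\tau-\tau_0|^3$. Since $j(\tau_0)$ is algebraic,
  the theorem of David and Hirata-Kohno~\cite[Th.\,1.6]{dhk} implies
  that
  $$
  \log|\tau-\tau_0|\geq -C(\tau_0)\max(1,\hgt(\tau))
  $$
  for all imaginary quadratic $\tau\not=\tau_0$ (this formulation is
  given in~\cite[\S\,3]{hab}; for $a=0$, Liouville's inequality
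  suffices). This proves~\eqref{eq-pointwise}, and the bound for
  $\|R_v^0\|_1$ follows from~\eqref{eq-h}.

  Fix a smooth function $\omega\colon\Rr\to[0,1]$ which equals~$1$ on
  $(-\infty,1]$ and $0$ on $[2,+\infty)$. For $0<\rho<1/2$, put
  $$
  \psi=\omega(\rho\Lambda)\bigl(1-\omega(\rho^{-2}|j-a|^2)\bigr).
  $$
  Both $\psi$ and $\psi R$ are smooth and compactly supported on~$Y$.
  The zeros of $j-a$ have order at most~$3$, so
  $\mu(\{\psi\not=1\})\ll\rho^{2/3}$. The Cauchy--Schwarz inequality
  then gives $\mu(R)-\mu(\psi R)\ll\rho^{1/3}$.

  On the support of $\psi$ in~$F$, we have $y\ll\rho^{-1}$ and
  $|j-a|\geq\rho$. For large~$y$, the second factor of $\psi$
  equals~$1$, and the partial derivatives of $\Lambda$ and of
  $\log|j-a|$ of any given positive order are bounded. It follows that
  $(1+\mcL)^k\psi$ and $(1+\mcL)^k(\psi R)$ are $O(\rho^{-b})$, for some
  $b\geq 1$ depending only on~$k$.

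  Proposition~\ref{pr-smooth}, applied to $\psi$ with the trivial
  character, gives
  $$
  \sum_{\fa\in G}(1-\psi(\fa))\ll h\rho^{2/3}+\rho^{-b}N^{1/2-\delta_0}.
  $$
  Now write
  $$
  R_v^0=\bigl(\psi R-\mu(\psi R)\bigr)+(1-\psi)R
  +\bigl(\mu(\psi R)-\mu(R)\bigr).
  $$
  We use Proposition~\ref{pr-smooth} for the first term
  and~\eqref{eq-pointwise} for the second. This yields
  $$
  \widehat{R_v^0}(\chi)\ll
  \bigl(h\rho^{1/3}+\rho^{-b}N^{1/2-\delta_0}\bigr)\log N.
  $$
  The choice $\rho=N^{-\delta_0/(2b)}$ proves the result with
  $\delta=\delta_0/(7b)$.
\end{proof}

\section{The case of singular moduli}\label{sec-main}

The first part of Theorem~\ref{th-1} is the case $v=X$ of the following
statement.

\begin{theorem}[Heights of products]\label{th-height}
  Let $v\in\Qb(X)$ be non-zero with $\deg v\not=0$, and let $\eps>0$. If
  $N$ is large enough in terms of $v$ and~$\eps$, then every function
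  $\alpha\colon Z_{\Delta}\to\Zz$ satisfies
  $$
  N^{-\eps}\|\alpha\|_1\leq
  \hgt\Bigl(\prod_{x\in Z_{\Delta}}v(x)^{\alpha(x)}\Bigr)
  \leq N^{\eps}\|\alpha\|_1.
  $$
  In particular, the numbers $v(x)$ for $x\in Z_{\Delta}$ are
  multiplicatively independent.
\end{theorem}

\begin{proof}
  We start with the upper bound. The point of $F$ representing a class
  has imaginary part $\sqrt{N}/(2a)$, where $a\leq\sqrt{N}$ is the norm
  of an invertible integral ideal in that class. Moreover
  $\log^+|j|\ll y$ on~$F$. The elements $x$ of $Z_{\Delta}$ are
  conjugate algebraic integers, so Lemma~\ref{lm-local}
  and~\eqref{eq-h} give
  $$
  \hgt(x)=\frac{1}{h}\sum_{\fa\in G}\log^+|j(\fa)|\ll
  \frac{\sqrt{N}}{h}\prod_{p\leq\sqrt{N}}\|A_p\|_1\ll N^{\eps/2}.
  $$
  The upper bound follows, since $\hgt(v(x))\ll 1+\hgt(x)$.

  For the lower bound, we view $\alpha$ as a function on~$G$ through the
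  bijection $\fa\mapsto j(\fa^{-1})$. The product is then
  $$
  \gamma=\prod_{\fa\in G}v(j(\fa^{-1}))^{\alpha(\fa)}.
  $$
  Let $M$ be a finite Galois extension of~$\Qq$ containing $K_{\Delta}$
  and the coefficients of~$v$. For each $\fb\in G$, choose a lift
  $\sigma_{\fb}\in\Gal(M/K)$, and let $v_{\fb}$ be the conjugate of~$v$
  by~$\sigma_{\fb}$. All estimates below are uniform in these choices,
  because $v$ has only finitely many conjugates. We have
  $\log|\sigma_{\fb}(\gamma)|=(\mcM\alpha)(\fb)$, where
  $\mcM=\mcM_0+\mcR$ is the operator on $C(G)$ given by
  $$
  \mcM_0\alpha=(\deg v)\,\alpha*\Lambda+\widehat{\alpha}(1)\,m,
  \quad\quad
  (\mcR\alpha)(\fb)=(\alpha*R^0_{v_{\fb}})(\fb),
  $$
  and $m(\fb)=\mu(R_{v_{\fb}})=O(1)$.

  The function $|\mcR\alpha|$ is bounded pointwise by the sum of
  $|\alpha*R^0_{v'}|$ over the conjugates $v'$ of~$v$.
  Proposition~\ref{pr-remainder} therefore gives
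  \begin{equation}\label{eq-R}
    \|\mcR\|_1\ll N^{1/2}(\log N)^2,\quad\quad
    \|\mcR\|_2\ll N^{1/2-\delta}.
  \end{equation}

  We next invert~$\mcM_0$. Fix $\kappa$ with $0<\kappa<\delta/4$. Since
  $\Lambda>0$ and $\mu(\Lambda)=+\infty$, there are smooth compactly
  supported functions $\varphi\leq\Lambda$ with $\mu(\varphi)$
  arbitrarily large. By Proposition~\ref{pr-smooth} and~\eqref{eq-h}, it
  follows that $\widehat{\Lambda}(1)/h\to+\infty$ as $N\to+\infty$. If
  $\beta=\mcM_0\alpha$ for some $\alpha\in C(G)$, then
  $$
  \widehat{\beta}(1)=
  \bigl((\deg v)\widehat{\Lambda}(1)+\widehat{m}(1)\bigr)\widehat{\alpha}(1).
  $$
  Since $\deg v\not=0$ and $\widehat{m}(1)\ll h$, we get
  $|\widehat{\alpha}(1)|\leq|\widehat{\beta}(1)|/h$ for $N$ large. Thus,
  for $r\in\{1,2\}$, we have
  $$
  \|\widehat{\alpha}(1)m\|_r\ll h^{1/r-1}|\widehat{\beta}(1)|\leq\|\beta\|_r.
  $$
  Now $(\deg v)\alpha=\Lambda^{-1}*(\beta-\widehat{\alpha}(1)m)$, so
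  Proposition~\ref{pr-inverse} gives
  $\|\alpha\|_r\ll N^{-1/2+\kappa}\|\beta\|_r$. Hence $\mcM_0$ is
  invertible, and
  \begin{equation}\label{eq-M0}
    \|\mcM_0^{-1}\|_r\ll N^{-1/2+\kappa}\quad\text{ for } r\in\{1,2\}.
  \end{equation}

  Put $T=-\mcM_0^{-1}\mcR$, so that $\mcM=\mcM_0(1-T)$. By~\eqref{eq-R}
  and~\eqref{eq-M0}, for $N$ large we have
  $$
  \|T\|_1\leq N^{2\kappa},\quad\quad \|T\|_2\leq N^{-\delta/2}.
  $$
  The first bound does not make $T$ a contraction on~$\ell^1$, but the
  second shows that a fixed power of $T$ is one. Indeed, let
  $n=\lceil 2/\delta\rceil$, which does not depend on~$\kappa$.
  By~\eqref{eq-norms}, we have $\|T^n\|_1\leq h^{1/2}N^{-1}\leq 1/2$.
  The identity
  $$
  (1-T)^{-1}=(1+T+\cdots+T^{n-1})(1-T^n)^{-1}
  $$
  then gives $\|(1-T)^{-1}\|_1\leq 2nN^{2n\kappa}$. Together
  with~\eqref{eq-M0}, this proves that
  \begin{equation}\label{eq-l1}
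    \sum_{\fb\in G}\bigl|\log|\sigma_{\fb}(\gamma)|\bigr|=
    \|\mcM\alpha\|_1\gg N^{1/2-(2n+1)\kappa}\|\alpha\|_1.
  \end{equation}

  Finally, we keep only the archimedean places in
  $2\hgt(\gamma)=\hgt(\gamma)+\hgt(\gamma^{-1})$. Every embedding
  of~$M$ is either an element of $\Gal(M/K)$ or the complex conjugate
  of one, so
  $$
  2\hgt(\gamma)\geq\frac{1}{[M:K]}\sum_{\sigma\in\Gal(M/K)}
  \bigl|\log|\sigma(\gamma)|\bigr|.
  $$
  The group $\Gal(M/K)$ is a disjoint union of $[M:K]/h$ systems of
  lifts, and~\eqref{eq-l1} applies to each of them. By~\eqref{eq-h}, we
  conclude that
  $$
  \hgt(\gamma)\gg N^{-(2n+1)\kappa}(\log N)^{-1}\|\alpha\|_1.
  $$
  It remains to choose $\kappa$ so that $(2n+1)\kappa<\eps$.
\end{proof}

\begin{corollary}\label{cor-field}
  Let $v\in\Qq(X)$ be non-zero with $\deg v\not=0$, and let $N$ be
  large. For any $\alpha\colon Z_{\Delta}\to\Zz$, the number
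  $\gamma=\prod_x v(x)^{\alpha(x)}$ and the function $\alpha$ have the
  same stabilizer in $\Gal(K_{\Delta}/\Qq)$. In particular, $\gamma$ is
  rational if and only if $\alpha$ is constant.
\end{corollary}

\begin{proof}
  The quotient $\sigma(\gamma)/\gamma$ is the product with exponents
  $\alpha\circ\sigma^{-1}-\alpha$. By Theorem~\ref{th-height}, it
  equals~$1$ only if these exponents vanish. The last assertion follows
  because the Galois group acts transitively on~$Z_{\Delta}$.
\end{proof}

\section{Sums of multiplicative characters}\label{sec-sums}

We return to the sums of~\cite{ku}. Fix a non-constant polynomial
$v\in\Zz[X]$. For a prime $q$ totally split in $K_{\Delta}$, we
consider
$$
S_{\Delta,q}(\xi)=\sum_{\substack{x\in\Ff_q\\H_{\Delta}(x)=0}}\xi(v(x))
$$
as a random variable on the group of characters $\xi$
of~$\Ff_q^{\times}$, with the convention $\xi(0)=0$. The first part of
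the next result contains Theorem~\ref{th-1}\,(2). It also follows from
Theorem~\ref{th-height} and the general criterion of~\cite[\S\,6]{ku}.

\begin{proposition}\label{pr-sums}
  \emph{(1)} Fix $\Delta$ with $N$ large. As $q\to+\infty$, the sums
  $S_{\Delta,q}$ converge in law to $U_1+\cdots+U_h$, where the $U_i$
  are independent and uniform on the unit circle.
  \par
  \emph{(2)} Let $0<\eps<1$. If $N\to+\infty$ and
  $N\leq(\log q)^{2-\eps}$, then $S_{\Delta,q}/\sqrt{h}$ converges in
  law to a standard complex Gaussian.
\end{proposition}

\begin{proof}
  Fix an integer $\ell\geq 2$, and let $\fq$ be a prime ideal of
  $K_{\Delta}$ above~$q$. Consider the algebraic integers
  $$
  v(x_1)\cdots v(x_a)-v(x'_1)\cdots v(x'_b),\quad\quad a+b\leq\ell,
  $$
  with $x_i$ and $x'_i$ in $Z_{\Delta}$, together with the numbers
  $v(x)$ themselves. We claim that none of the non-zero ones lies
  in~$\fq$, once $q$ is large in case~(1), or $N$ is large in case~(2).
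  In the first case, there are only finitely many such numbers. In the
  second, their heights are at most $\ell N^{\eps/8}+1$. If a non-zero
  one belonged to~$\fq$, taking its norm would give
  $\log q\leq 2h(\ell N^{\eps/8}+1)$, contrary to the assumption on~$q$.

  In particular, $Z_{\Delta}$ reduces to $h$ distinct roots in~$\Ff_q$,
  at which $v$ does not vanish. By orthogonality, the mean of
  $S_{\Delta,q}^a\overline{S}_{\Delta,q}^{\,b}$ for $a+b\leq\ell$ is the
  number of tuples for which the difference above is zero. By
  Theorem~\ref{th-height}, these are the tuples where $a=b$ and
  $(x'_i)$ is a permutation of~$(x_i)$. So this moment equals the
  corresponding moment of $U_1+\cdots+U_h$. It is zero if $a\not=b$, and
  it is $(a!+o(1))h^a$ as $h\to+\infty$ if $a=b$. Both statements follow
  by the method of moments.
\end{proof}

\section{Several discriminants}\label{sec-several}

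Galois theory allows us to separate singular moduli that belong to
different imaginary quadratic fields, up to genus characters.

\begin{theorem}[Relations and genera]\label{th-genus}
  There exists $N_0$ with the following property. Let $\mathcal{D}$ be
  a finite set of negative discriminants different from~$-3$, and let
  $\alpha_{\Delta'}\colon Z_{\Delta'}\to\Zz$ be functions such that
  $$
  \prod_{\Delta'\in\mathcal{D}}\ \prod_{x\in Z_{\Delta'}}x^{\alpha_{\Delta'}(x)}
  $$
  lies in an abelian extension of~$\Qq$. Suppose that
  $\Delta\in\mathcal{D}$ satisfies $|\Delta|\geq N_0$, and that no other
  element of $\mathcal{D}$ defines the same quadratic field. Then
  $\alpha_{\Delta}$ is constant on each genus.
\end{theorem}

\begin{proof}
  The space $V=\Qb^{\times}\otimes_{\Zz}\Cc$ is a union of
  finite-dimensional representations of finite quotients of
  $\Gal(\Qb/\Qq)$. It is therefore the direct sum of its isotypic
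  components. Let $\Pi$ be the projection onto those components that
  correspond to irreducible representations of dimension~$2$ whose
  determinant is the quadratic character of $K=\Qq(\sqrt{\Delta})$.

  The Galois group acts on $C(G)$ through its action on~$Z_{\Delta}$,
  and the linear map
  $$
  \iota\colon C(G)\to V,\quad\quad
  \iota(\alpha)=\sum_{\fa\in G}j(\fa)\otimes\alpha(\fa)
  $$
  is equivariant. It is injective by Theorem~\ref{th-1}, if $N_0$ is
  large enough.

  Each real character of~$G$ spans a stable line in $C(G)$. If $\chi$ is
  not real, then $\Gal(K_{\Delta}/K)$ acts on the functions $\chi$ and
  $\bar{\chi}$ by distinct and mutually inverse characters, and complex
  conjugation exchanges these two functions. They therefore span an
  irreducible representation whose determinant is the quadratic
  character of~$K$.

  The same description holds for the other $\Delta'\in\mathcal{D}$, with
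  a different determinant. So $\Pi$ kills the singular moduli of these
  discriminants. It also kills all non-zero elements of abelian
  extensions of~$\Qq$. The assumption thus gives
  $\Pi(\iota(\alpha_{\Delta}))=0$. Since $\iota$ is injective,
  $\alpha_{\Delta}$ is a linear combination of real characters, so it is
  constant on the cosets of~$G^2$.
\end{proof}

\begin{example}
  (1) Genera cannot be replaced by Galois orbits in
  Theorem~\ref{th-genus}. Let $X$ be large, and consider the fundamental
  discriminants $\Delta=5d$, with $d<0$ coprime to~$15$ and
  $X/2<|\Delta|\leq X$. Their number is $\gg X$. Let $\chi_{\Delta}$ be
  the non-trivial genus character attached to $K(\sqrt{5})/K$, and put
  $$
  \gamma_{\Delta}=\prod_{\fa\in G}j(\fa)^{\chi_{\Delta}(\fa)}.
  $$
  This number is fixed by $\ker\chi_{\Delta}$ and by complex
  conjugation, so it lies in $\Qq(\sqrt{5})$. By the theorem of Gross
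  and Zagier~\cite[Cor.\,1.6]{gz}, applied to the discriminants $\Delta$
  and~$-3$, every prime dividing the norm of $j(\fa)$ is at most
  $3|\Delta|/4$. All the $\gamma_{\Delta}$ therefore lie in a single
  group of $S$-units of $\Qq(\sqrt{5})$, of rank $O(X/\log X)$. Hence
  there is a non-trivial relation
  $\prod_{\Delta}\gamma_{\Delta}^{n_{\Delta}}=1$. Its exponents
  $n_{\Delta}\chi_{\Delta}$ are non-constant whenever
  $n_{\Delta}\not=0$.
  \par
  (2) The number of non-zero singular moduli of fundamental discriminant
  with $|\Delta|\leq X$ has order of magnitude~$X^{3/2}$. By the first
  example, the group of all multiplicative relations between them has
  rank $\gg X$. The number of genera of discriminant~$\Delta$ is at most
  the number of divisors of~$|\Delta|$, so Theorem~\ref{th-genus} shows
  that this rank is $O(X\log X)$.
\end{example}

Our method needs the term $(\deg v)\Lambda$. It gives no information for
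a function such as $v=X/(X-1728)$, and it leaves the following problem
open.

\begin{question}
  Let $v\in\Qb(X)$ be non-constant with $\deg v=0$. Are the numbers
  $v(x)$, for $x\in Z_{\Delta}$, multiplicatively independent when
  $|\Delta|$ is large?
\end{question}

\end{document}
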